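\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{No local collapsing for mean convex flows and translating solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a mean convex mean curvature flow in $\R^{n+1}$ is noncollapsed inside any ball which it enclosed at an earlier time. The constant depends only on $n$ and on the ratio of the elapsed time to the squared radius. As a consequence, every continuous viscosity solution of the arrival time equation is locally $C^{1,1}$, with estimates depending only on its oscillation, and all its singularities are spherical or cylindrical. We also prove, in every dimension, that an entire translating graph is convex if and only if it has at most quadratic growth.
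\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ moves by mean curvature flow (MCF) if $\partial_tx=-H\nu$. In this paper $n\ge2$, the hypersurface $M_t$ is the boundary of a closed domain $K_t$, and $\nu$ is the outer unit normal. By a {\it smooth mean convex flow} in an open set $\Omega$ we mean a smooth family of relatively closed domains $K_t\subset\Omega$ whose boundaries $M_t$ in $\Omega$ move by MCF with $H>0$. The spacetime track is required to be properly embedded, and $M_t$ may be empty.

Singularities of MCF are modelled on ancient flows. Basic examples are the {\it translating solitons}, which satisfy $H=-\langle\nu,e_{n+1}\rangle$. The graph of a function $f$ is a translating soliton when
\begin{equation}\label{trans}
\Div\frac{Df}{\sqrt{1+|Df|^2}}=\frac1{\sqrt{1+|Df|^2}} .
\end{equation}
Two solutions of \eqref{trans} are the bowl soliton, which is entire and grows quadratically, and the {\it grim hyperplane} $f=-\log\cos x_1$.

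A mean convex flow is {\it $\alpha$-noncollapsed} at $x\in M_t$ if, of the two open balls of radius $\alpha/H(x,t)$ tangent to $M_t$ at $x$, one is contained in $K_t$ and the other is disjoint from $K_t$. The flow is {\it noncollapsed} if this holds everywhere with one $\alpha>0$. The bowl soliton is noncollapsed, and the grim hyperplane is not. Tasayco and Zhou \cite{TZ} characterized the grim hyperplane among mean convex translating solitons in $\R^3$ and $\R^4$ by a growth condition. Their proof compares $|A|$ with the positive Jacobi field $H$. We will compare the same two quantities on an arbitrary mean convex flow, in order to decide where collapsing can occur.

The structure theory of mean convex flows rests on noncollapsing. By the work of White \cite{W1,W2,W3}, Sheng--Wang \cite{SW} and Andrews \cite{An}, a flow starting from a smooth compact mean convex domain is noncollapsed, with a constant determined by the initial domain. Haslhofer and Kleiner \cite{HK} derived local curvature and convexity estimates from noncollapsing. Brendle and Naff \cite{BN} localized the estimate of Andrews, assuming a positive lower bound for $H$ and noncollapsing at the initial time. The convexity results of \cite{La,LNZ,Ch} need no noncollapsing, but they assume curvature pinching together with area or integral bounds. Our main result assumes none of these conditions.

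\begin{theorem}\label{thm1}
Let $K_t$, $t\in[0,T]$, be a smooth mean convex flow in the ball $B_R\subset\R^{n+1}$. Suppose that $K_0=B_R$ and $T\le mR^2$. Then at every point of $M_t\cap B_{R/2}$, $t\in[0,T]$:
\begin{enumerate}
\item[(i)] $H\ge R^{-1}e^{-C(1+m)}$;
\item[(ii)] the flow is $\alpha$-noncollapsed with $\alpha=e^{-C(1+m)}$, and the two balls lie in $B_R$;
\item[(iii)] $|\nabla^lA|\le C(n,m,l)\,H^{l+1}$ for every $l\ge0$.
\end{enumerate}
Here $C$ depends only on $n$.
\end{theorem}

The condition $K_0=B_R$ says only that the hypersurface starts outside the ball. Nothing is assumed about the way in which it enters. Thin grim hyperplanes show that the condition cannot be dropped.

As a first consequence, noncollapsing at the initial time is not needed in the setting of \cite{BN}.

\begin{cor}\label{cor1}
Let $K_t$, $t\in[-R^2,0]$, be a smooth mean convex flow in $B_R$ with $H\ge\delta/R$, where $0<\delta\le1$. Then the flow is $\alpha$-noncollapsed in $B_{R/2}\times[-R^2/2,0]$, with $\alpha>0$ depending only on $n$ and $\delta$.
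\end{cor}

Noncollapsed ancient flows can now be recognized by their size alone.

\begin{cor}\label{cor2}
A smooth mean convex flow $K_t$, $t\in(-\infty,0]$, in $\R^{n+1}$ with $M_t\ne\emptyset$ is noncollapsed if and only if there are $c>0$ and $t_i\to-\infty$ such that $K_{t_i}\supset B_{c\sqrt{|t_i|}}$. In that case it is convex.
\end{cor}

Theorem \ref{thm1} also applies past singularities. A mean convex flow in $\R^N$ is described by its {\it arrival time} $u$, for which $K_t=\{u\ge t\}$. This function solves the degenerate elliptic equation
\begin{equation}\label{AT}
\Delta u-\frac{D^2u(Du,Du)}{|Du|^2}=-1
\end{equation}
in the viscosity sense. For the solution vanishing on the boundary of a smooth bounded domain with $H>0$, Evans and Spruck \cite{ES} proved Lipschitz continuity. Colding and Minicozzi \cite{CM2} proved that this solution is twice differentiable with bounded second derivatives. Both results use the boundary of the domain. To our knowledge, no interior estimates were available for general solutions of \eqref{AT}.

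\begin{theorem}\label{thm2}
Let $u$ be a continuous viscosity solution of \eqref{AT} in an open set $\Omega\subset\R^N$, $N\ge2$. Then $u\in C^{1,1}_{\rm loc}(\Omega)$. If $\overline B_R\subset\Omega$ and $\osc_{B_R}u\le mR^2$, then
\begin{equation}\label{C11}
\sup_{B_{R/2}}|Du|\le R\,e^{C(N)(1+m)},\qquad \|D^2u\|_{L^\infty(B_{R/2})}\le C(N,m).
\end{equation}
Moreover, $u$ is smooth outside its critical set, which has Hausdorff dimension at most $N-2$. At a critical point $x_0$, every sequence $r_i\to0$ has a subsequence along which
\[
\frac{u(x_0+r_ix)-u(x_0)}{r_i^2}\longrightarrow-\frac{|Px|^2}{2j}\quad\text{in }C^1_{\rm loc}(\R^N),
\]
where $1\le j\le N-1$ and $P$ is an orthogonal projection of rank $j+1$.
\end{theorem}

The regularity is optimal, since the arrival time need not be $C^2$ (see \cite{Il,CM2}). Theorem \ref{thm2} applies wherever the arrival time is continuous. In particular it allows rough or noncompact initial domains and arbitrary boundary conditions, in every dimension. Bamler and Lai \cite{BL} proved that near a multiplicity one cylindrical singularity a flow consists of the level sets of a continuous function. For level set flows, Theorem \ref{thm2} gives the converse.

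We return to translating solitons. Spruck and Xiao \cite{SX} proved that entire solutions of \eqref{trans} are convex when $n=2$. D\'avila, del Pino and Wei \cite{DDW} constructed nonconvex entire solutions for every $n\ge8$. Wang \cite{Wa} showed that convex entire solutions have at most quadratic growth. We prove that this property characterizes them.

\begin{theorem}\label{thm3}
For an entire solution $f$ of \eqref{trans} on $\R^n$, $n\ge2$, the following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is convex;
\item[(b)] $f(x)\le C(1+|x|^2)$ for some constant $C$;
\item[(c)] $\liminf_{R\to\infty}R^{-2}\sup_{B_R}f<\infty$.
\end{enumerate}
Furthermore, if $f$ solves \eqref{trans} only in $B_R$, with $R\ge1$ and $f\le f(0)+mR^2$, then
\begin{equation}\label{transest}
|Df(0)|\le R\,e^{C(n)(1+m)},\qquad |D^2f(0)|\le C(n,m).
\end{equation}
\end{theorem}

Interior gradient estimates for \eqref{trans} were obtained in \cite{GJJ}. The point of \eqref{transest} is that it has the scaling of the bowl soliton. By the classification in \cite{BL}, the flows in Corollary \ref{cor2} are shrinking spheres, ancient ovals, bowl solitons, or the entire translating solitons of \cite{HIMW}, possibly times a Euclidean factor. So the graphs in Theorem \ref{thm3} are of the last two types. The examples of \cite{DDW} show that for $n\geq 8$ a growth condition is necessary in Theorem \ref{thm3}, and that $\alpha$ must depend on $m$ in Theorem \ref{thm1}.

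The proof of Theorem \ref{thm1} has two parts. In Section \ref{sec2} we bound $H$ from below, by a parabolic version of the logarithmic estimate of Bombieri--De Giorgi--Miranda \cite{BDM}. In Section \ref{sec3} we bound the quotients by $H$ of $|A|$ and of the curvatures of the two touching balls. The differential inequalities for these quotients go back to Huisken \cite{H1}, Huisken--Sinestrari \cite{HS}, Andrews \cite{An} and Brendle \cite{Br}, who used them to preserve or improve initial bounds. We observe that, once $H$ is bounded below, they contain a superlinear absorption term. This makes initial and boundary bounds unnecessary.

\section{Lower bound for the mean curvature}\label{sec2}

In this section and the next, $K_t$ is a flow as in Theorem \ref{thm1}, rescaled so that $R=8$. We put $K_t=B_8$ and $M_t=\emptyset$ for $t<0$. We write $D$ for the Euclidean derivative, $\nabla$ and $\Delta$ for the operators of $M_t$, and $\Box=\partial_t-\Delta$, where $\partial_t$ follows the normal motion. The letters $C,c$ denote positive constants depending only on $n$, unless stated otherwise. Recall from \cite{H1} that
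\begin{equation}\label{evol}
\begin{gathered}
\partial_t\nu=\nabla H,\qquad \partial_t\,d\mu=-H^2d\mu,\\
\Box H=|A|^2H,\qquad \Box|A|^2=2|A|^4-2|\nabla A|^2 .
\end{gathered}
\end{equation}

For a locally Lipschitz function $\phi$ on an open subset $O$ of the spacetime track, we say that $\Box\phi\le\Div Y+F$ holds {\it weakly} if, for almost every $t$,
\[
\int_{M_t}\big(\xi\,\partial_t\phi+\langle\nabla\phi+Y,\nabla\xi\rangle-F\xi\big)\le0
\]
for all Lipschitz functions $\xi\ge0$ with compact support in the time $t$ slice of $O$.

The first lemma is a case of White's one-sided minimization \cite{W1}.

\begin{lemma}\label{lem1}
The area of $M_t$ is at most $|\partial B_8|$.
\end{lemma}

{\bf Proof.} Since $K_0=B_8$ and $H>0$, the set $B_8\setminus K_t$ is foliated by the hypersurfaces $M_s$, $s<t$. Their normals form a unit vector field $\nu$ with Euclidean divergence $H$. For $0\le\eta\in C_c^\infty(B_8)$ the divergence theorem gives
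\[
\int_{M_t}\eta=-\int_{B_8\setminus K_t}\big(\eta H+\langle D\eta,\nu\rangle\big)\le\int_{B_8}|D\eta| .
\]
Now let $\eta$ increase to $1$ through radial cutoff functions. \qed

\medskip
The second lemma is the mean value inequality for MCF (compare \cite{E}).

\begin{lemma}\label{lem2}
Let $x_0\in M_{t_0}\cap B_7$. Let $g\ge0$ be locally Lipschitz and satisfy $\Box g\le0$ weakly in $B_{1/2}(x_0)$ for $t\le t_0$. Then
\[
g(x_0,t_0)\le C\sup_{t\le t_0}\int_{M_t\cap B_{1/2}(x_0)}g .
\]
\end{lemma}

{\bf Proof.} Let
\[
\Phi=(4\pi(t_0-t))^{-n/2}e^{-|x-x_0|^2/4(t_0-t)},\qquad \xi=\zeta^2\Phi,
\]
where $\zeta(x,t)$ is a fixed cutoff function which equals $1$ near $(x_0,t_0)$ and is supported in $B_{1/2}(x_0)\times(t_0-1,t_0]$. Denoting by $\xi_t$ the time derivative at a fixed point of $\R^{n+1}$, we have
\begin{align*}
(\partial_t+\Delta-H^2)\xi&=\xi_t+\Div_{M_t}D\xi-2H\langle D\xi,\nu\rangle-H^2\xi\\
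&\le\xi_t+\Div_{M_t}D\xi+\langle D\xi,\nu\rangle^2/\xi .
\end{align*}
Near $(x_0,t_0)$ the last expression vanishes, by the identity behind Huisken's monotonicity formula \cite{H2}. Elsewhere it is bounded by $C$. Hence
\[
\frac d{dt}\int_{M_t}g\xi\le C\int_{M_t\cap B_{1/2}(x_0)}g .
\]
Integrate over $(t_0-1,t_0)$, and note that $\int_{M_t}g\xi\to g(x_0,t_0)$ as $t\to t_0$. \qed

\begin{prop}\label{prop1}
On $M_t\cap B_7$ we have $H\ge\delta$, where $\delta=e^{-CT}$.
\end{prop}

{\bf Proof of Proposition \ref{prop1}.} Let $w=F(H)$, where $F(h)=\log(1+1/h)$. Then
\[
F'=-\frac1{h(1+h)}<0,\qquad F''=(1+2h)(F')^2\ge(F')^2,\qquad hF(h)\le1 .
\]
By \eqref{evol} it follows that
\begin{equation}\label{w}
\Box w\le-|\nabla w|^2,\qquad 0\le Hw\le1 .
\end{equation}
Choose $\eta\in C_c^\infty(B_8)$, independent of time, with $0\le\eta\le1$ and $\eta=1$ on $B_{15/2}$. Along the flow $\partial_t\eta=-H\langle D\eta,\nu\rangle$. By \eqref{w} and Lemma \ref{lem1},
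\begin{align*}
\frac d{dt}\int_{M_t}\eta^2w
&\le\int_{M_t}\Big(-2\eta\langle\nabla\eta,\nabla w\rangle-\eta^2|\nabla w|^2+2\eta|D\eta|Hw\Big)\\
&\le\int_{M_t}\big(|D\eta|^2+2|D\eta|\big)\le C .
\end{align*}
Since $M_0$ is empty, $\int_{M_t}\eta^2w\le CT$ for all $t\le T$. Lemma \ref{lem2} now gives $w\le CT$ on $M_t\cap B_7$, and so $1/H\le e^{CT}$ there. \qed

\section{Proofs of Theorem \ref{thm1} and its corollaries}\label{sec3}

The following lemma will be applied to three different curvature quotients.

\begin{lemma}\label{lem3}
Let $r\in\{6,7\}$ and let $a,b,\kappa,q_0$ be positive constants. Let $q$ be a positive locally Lipschitz function on the part of the flow in $B_r$, and put $\phi=\log q$. Suppose that on the set $\{q>q_0\}$ there is a locally bounded tangent vector field $Y$ such that, weakly,
\begin{align}
\Box\phi&\le b|\nabla\phi|^2-a|Y|^2,\label{I}\\
\Box\phi&\le b|\nabla\phi|^2+\Div Y-\kappa q .\label{II}
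\end{align}
Then $q\le2q_0+C(1+T)/\kappa$ in $B_{r-1}$, where $C=C(n,a,b)$.
\end{lemma}

{\bf Proof of Lemma \ref{lem3}.} In this proof $C$ may depend on $a$ and $b$. Put $p=3+2b+2/a$ and
\[
G=G(\phi)=(e^\phi-2q_0)_+^p .
\]
Differentiating with respect to $\phi$, one finds
\begin{equation}\label{G}
G'\ge pG,\qquad G''\ge pG',\qquad (G')^2\le2GG''.
\end{equation}
By \eqref{I} we have $\Box G\le(bG'-G'')|\nabla\phi|^2\le0$ weakly in $B_r$. So it suffices to bound the integral of $G$.

Let $0\le\eta\in C_c^\infty(B_r)$ be independent of time. Since $-2\eta H\langle D\eta,\nu\rangle-H^2\eta^2\le|D\eta|^2$, we have
\begin{equation}\label{dG}
\frac d{dt}\int_{M_t}\eta^2G\le\int_{M_t}\eta^2G'\partial_t\phi+\int_{M_t}G|D\eta|^2 .
\end{equation}
We test \eqref{I} with $\eta^2(G'-G)$, which is at least $\frac12\eta^2G'$, and we test \eqref{II} with $\eta^2G$. Both functions have compact support in $\{q>q_0\}$. Adding the results gives
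\begin{align*}
\int_{M_t}\eta^2G'\partial_t\phi\le\int_{M_t}\Big(&-\langle\nabla(\eta^2G'),\nabla\phi\rangle+b\eta^2G'|\nabla\phi|^2-\frac a2\eta^2G'|Y|^2\\
&-\langle Y,\nabla(\eta^2G)\rangle-\kappa q\eta^2G\Big).
\end{align*}
By \eqref{G} and Young's inequality,
\begin{align*}
-\langle\nabla(\eta^2G'),\nabla\phi\rangle&\le-\frac p2\eta^2G'|\nabla\phi|^2+4G|\nabla\eta|^2,\\
-\langle Y,\nabla(\eta^2G)\rangle&\le\frac a2\eta^2G'|Y|^2+\frac1a\eta^2G'|\nabla\phi|^2+\frac4aG|\nabla\eta|^2 .
\end{align*}
As $p/2\ge b+1/a$, the inequality \eqref{dG} becomes
\[
\frac d{dt}\int_{M_t}\eta^2G\le\int_{M_t}G\big(C|D\eta|^2-\kappa q\eta^2\big).
\]

Now take $\eta=\zeta^{p+1}$, where $0\le\zeta\in C_c^\infty(B_r)$ is a fixed function equal to $1$ on $B_{r-1/2}$. (The computation above only needs $\eta\in C^1$.) The integrand on the right is at most $G\zeta^{2p}(C-\kappa q\zeta^2)$. This is positive only where $q\zeta^2\le C/\kappa$, and at such points
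\[
G\zeta^{2p}\le(q\zeta^2)^p\le(C/\kappa)^p .
\]
By Lemma \ref{lem1}, $\frac d{dt}\int_{M_t}\eta^2G\le C\kappa^{-p}$. Since $M_0$ is empty, $\int_{M_t}\eta^2G\le C\kappa^{-p}T$. Lemma \ref{lem2} then gives $G\le C\kappa^{-p}T$ in $B_{r-1}$, which proves the lemma. \qed

\medskip
We first take $q=|A|/H$. The vector field will come from Simons' identity, used as in \cite{H1,HS,La}.

\begin{prop}\label{prop2}
On $M_t\cap B_6$ we have $|A|\le\Lambda H$, where $1\le\Lambda\le e^{C(1+T)}$.
\end{prop}

{\bf Proof of Proposition \ref{prop2}.} Let $q=|A|/H$, $q_0=2$ and $E=|\nabla A|/|A|$. We work on the set $\{q>2\}$ in $B_7$. There $A/|A|$ lies in the compact set of symmetric matrices of norm $1$ with trace in $[0,\frac12]$. Every matrix in this set has both a positive and a negative eigenvalue. We draw two conclusions from this.

First, $\nabla A$ is totally symmetric by the Codazzi equations. A nonzero tensor of the form $v_iA_{jk}$ can be totally symmetric only if $A$ has rank one. So equality cannot hold in the Cauchy--Schwarz inequality $|\nabla|A||\le|\nabla A|$ unless $\nabla A=0$, and by compactness
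\[
|\nabla A|^2-|\nabla|A||^2\ge c_1|\nabla A|^2,\qquad c_1=c_1(n)>0 .
\]
By \eqref{evol}, $\Box|A|\le|A|^3-c_1|A|E^2$. Put $\psi=\log|A|$, so that $|\nabla\psi|\le E$ and $\nabla\log H=\nabla\psi-\nabla\phi$. Then
\begin{equation}\label{A1}
\Box\phi\le-c_1E^2+|\nabla\psi|^2-|\nabla\psi-\nabla\phi|^2\le-\frac{c_1}2E^2+\frac2{c_1}|\nabla\phi|^2 .
\end{equation}

Second, consider Simons' identity in the symmetrized form
\[
\nabla_{(i}\nabla_{j)}A_{kl}-\nabla_{(k}\nabla_{l)}A_{ij}=S_{ijkl},\qquad S_{ijkl}=A_{ij}(A^2)_{kl}-(A^2)_{ij}A_{kl}.
\]
In terms of the principal curvatures, $|S|^2=\sum_{i,j}\lambda_i^2\lambda_j^2(\lambda_i-\lambda_j)^2$. By compactness again, $|S|^2\ge c_2|A|^6$ with $c_2=c_2(n)>0$. Define
\[
X_i=2|A|^{-4}S_{ijkl}\nabla_jA_{kl}.
\]
Then $|X|\le CE$. Since $S_{ijkl}=-S_{klij}$, we have $2S_{ijkl}\nabla_i\nabla_jA_{kl}=|S|^2$. Together with $|A|^2=q^2H^2\ge\delta^2q$, this gives
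\begin{equation}\label{A2}
\Div X\ge|A|^{-4}|S|^2-CE^2\ge c_2\delta^2q-CE^2 .
\end{equation}

Choose $\theta=\theta(n)>0$ with $\theta C\le c_1/2$, where $C$ is the constant in \eqref{A2}, and put $Y=\theta X$. Then \eqref{A1} implies \eqref{I}, while \eqref{A1} and \eqref{A2} together imply \eqref{II} with $\kappa=\theta c_2\delta^2$. The constants $a$ and $b$ depend only on $n$. The result follows from Lemma \ref{lem3} and Proposition \ref{prop1}. \qed

\medskip
Next we apply Lemma \ref{lem3} to the two-point functions of Andrews \cite{An}. The identities \eqref{k1}--\eqref{k3} below are essentially those of Brendle \cite{Br}. We include the computation, treating the interior and exterior balls together.

\begin{prop}\label{prop3}
The flow is $\alpha$-noncollapsed at every point of $M_t\cap B_5$, where $\alpha=e^{-C(1+T)}$ and $\alpha/H\le1/5$.
\end{prop}

{\bf Proof of Proposition \ref{prop3}.} Fix a sign $s\in\{1,-1\}$. Let $\mathbf n=s\nu$, and let $\lambda_i$ and $h=sH$ be the principal curvatures and the mean curvature with respect to $\mathbf n$. Thus $\partial_tx=-h\mathbf n$ and $\partial_t\mathbf n=\nabla h$. Put $q_0=4\Lambda^2+5/\delta$. For $x\in M_t\cap B_6$ define
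\[
k(x,t)=\max\Big\{q_0H(x,t),\ \sup_{y\in M_t\cap B_7,\ y\ne x}\frac{2\langle x-y,\mathbf n(x,t)\rangle}{|x-y|^2}\Big\},\qquad q=\frac kH .
\]
By Propositions \ref{prop1} and \ref{prop2},
\begin{equation}\label{kbig}
k\ge5,\qquad k\ge4|A|,\qquad kH\ge4|A|^2,\qquad k\ge H .
\end{equation}
The open ball of radius $1/k$ centered at $x-\mathbf n/k$ lies in $B_7$ and does not meet $M_t$. It is therefore contained in $K_t$ if $s=1$, and disjoint from $K_t$ if $s=-1$. So it suffices to prove that $q\le e^{C(1+T)}$ in $B_5$.

Points $y$ with $|x-y|\ge\frac12$ contribute at most $4$ to the supremum, and points close to $x$ contribute at most $|A|+o(1)$. Neither affects the value of $k$. Hence, locally in spacetime, $k$ is the maximum of a compact family of functions with uniform $C^2$ bounds. In particular $k$ is locally Lipschitz and semiconvex, and by Alexandrov's theorem it has a second order expansion at almost every point.

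Let $(x,t)$ be such a point, with $t<T$ and $q>q_0$. The supremum is attained at some $y$ with $0<d:=|x-y|<\frac12$. The function
\[
Z=\frac12k(x,t)|x-y|^2-\langle x-y,\mathbf n(x,t)\rangle
\]
is nonnegative and vanishes at $(x,y,t)$. The ball above touches $M_t$ at $x$ and at $y$ from the same side, so
\[
\mathbf n_y=\mathbf n_x-k(x-y),\qquad\langle\mathbf n_x,\mathbf n_y\rangle=1-\tfrac12k^2d^2 .
\]
Let $e_i$ be principal directions at $x$, and write $2(x-y)/d^2=v+k\mathbf n_x$ with $v$ tangent at $x$. The vanishing of the derivative of $Z$ in $x$ gives
\begin{equation}\label{k1}
\nabla_ik=-(k-\lambda_i)v_i,\qquad\text{and moreover}\qquad \frac4{d^2}=k^2+|v|^2 .
\end{equation}
The vanishing of its derivative in $t$ gives
\begin{equation}\label{k2}
\begin{split}
\partial_tk&=h_xk^2+\frac2{d^2}(h_y-h_x)+\langle v,\nabla h\rangle\\
&=\frac12h_x(k^2-|v|^2)+\frac2{d^2}h_y+\langle v,\nabla h\rangle .
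\end{split}
\end{equation}

For the second derivatives we use normal coordinates at $x$ with frame $e_i$, and at $y$ with the reflected frame $e_i-2\langle e_i,x-y\rangle(x-y)/d^2$. Using $\Delta x=-h\mathbf n$, $\Delta\mathbf n=\nabla h-|A|^2\mathbf n$ and \eqref{k1}, we obtain
\begin{gather*}
\sum_iZ_{x_ix_i}=\frac{d^2}2\Big(\Delta k+|A|^2k-h_xk^2+2\langle v,\nabla k\rangle-\langle v,\nabla h\rangle\Big)+nk-h_x,\\
Z_{x_iy_i}=-(k-\lambda_i),\qquad \sum_iZ_{y_iy_i}=nk-h_y .
\end{gather*}
Since $\sum_i(Z_{x_ix_i}+2Z_{x_iy_i}+Z_{y_iy_i})\ge0$, the first line of \eqref{k2} yields
\begin{equation}\label{k3}
\Box k\le|A|^2k-2\sum_i\frac{(\nabla_ik)^2}{k-\lambda_i}.
\end{equation}

Put $\psi=\log k$ and $\phi=\log q$. By \eqref{kbig} we have $\frac34k\le k-\lambda_i\le\frac54k$. So \eqref{k3} implies
\begin{equation}\label{k4}
\partial_t\psi\le\Delta\psi+|A|^2-\tfrac12|\nabla\psi|^2 ,
\end{equation}
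and \eqref{k1} implies $|v|\le\frac43|\nabla\psi|$. Now multiply \eqref{k2} by $s/k$ and discard the term containing $sh_y=H(y,t)>0$. Since $H\le k$ and $|\nabla\log H|\le|\nabla\psi|+|\nabla\phi|$, we get
\begin{equation}\label{k5}
\begin{split}
-s\,\partial_t\psi&\le-\tfrac12kH+\frac Hk\Big(\tfrac12|v|^2+|v||\nabla\log H|\Big)\\
&\le-\tfrac12kH+3|\nabla\psi|^2+|\nabla\phi|^2 .
\end{split}
\end{equation}
Multiply \eqref{k4} by $1+\frac s8$, multiply \eqref{k5} by $\frac18$, and add. The coefficient of $|\nabla\psi|^2$ is negative. Using $|A|^2\le\frac14kH$ and $kH=qH^2\ge\delta^2q$, we find
\begin{equation}\label{k6}
\partial_t\psi\le\Big(1+\frac s8\Big)\Delta\psi+|A|^2-\frac{\delta^2}{32}\,q+|\nabla\phi|^2 .
\end{equation}

The inequalities \eqref{k4} and \eqref{k6} hold almost everywhere on $\{q>q_0\}$. They also hold weakly, because the coefficient of $\Delta\psi$ is positive in both, and the singular part of the Laplacian of a semiconvex function is nonnegative. Subtracting the inequality $\Box\log H\ge|A|^2$ from each of them, we obtain \eqref{I} and \eqref{II} with
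\[
Y=\frac s8\nabla\psi,\qquad a=b=1,\qquad\kappa=\frac{\delta^2}{32}.
\]
Lemma \ref{lem3} gives $q\le2q_0+C(1+T)\delta^{-2}\le e^{C(1+T)}$ in $B_5$. \qed

\medskip
We will use two results of Haslhofer and Kleiner \cite[Theorems 1.8 and 1.14]{HK}.
\begin{enumerate}
\item[(HK1)] If a smooth mean convex flow is $\alpha$-noncollapsed in $B_r(x)\times(t-r^2,t]$, where $x\in M_t$ and $H(x,t)\le1/r$, then $|\nabla^lA|(x,t)\le C(n,\alpha,l)\,r^{-l-1}$ for all $l\ge0$.
\item[(HK2)] A noncollapsed ancient flow in $\R^{n+1}$ with $H>0$ is convex. Each of its blow-down limits is a round shrinking sphere or cylinder of multiplicity one.
\end{enumerate}

{\bf Proof of Theorem \ref{thm1}.} With $R=8$ we have $T\le64m$, and (i) and (ii) follow from Propositions \ref{prop1} and \ref{prop3}. For $x\in M_t\cap B_4$ put $r=\min\{1,1/H(x,t)\}$. Then $B_r(x)\subset B_5$ and $r\ge\delta/H(x,t)$. So (iii) follows from (HK1). \qed

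\medskip
{\bf Proof of Corollary \ref{cor1}.} Define the arrival time $u$ on $B_R$, setting $u=-R^2$ outside $K_{-R^2}$ and $u=0$ on $K_0$. On the region swept out by the flow $|Du|=1/H$, so $u$ is Lipschitz with constant $R/\delta$. Let $x\in M_t\cap B_{R/2}$ with $t\ge-R^2/2$, and put $r=\delta R/4$. Then $u>t-R^2/4$ on $B_r(x)$, and hence $B_r(x)\subset K_{t-R^2/4}$. Apply Theorem \ref{thm1} in $B_r(x)$ with $m=4/\delta^2$. \qed

\medskip
{\bf Proof of Corollary \ref{cor2}.} Suppose that $K_{t_i}\supset B_{R_i}$ with $R_i=c\sqrt{|t_i|}$. Apply Theorem \ref{thm1} in $B_{R_i}\times[t_i,0]$ with $m=c^{-2}$. The constant $\alpha$ does not depend on $i$, and $R_i\to\infty$, so the flow is noncollapsed.

Conversely, a noncollapsed flow is convex by (HK2). Also by (HK2), every sequence of the sets $K_t/\sqrt{|t|}$ with $t\to-\infty$ subconverges to a ball or solid cylinder of radius at least $\sqrt2$, centered at the origin. Therefore
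\begin{equation}\label{size}
K_t\supset B_{\sqrt{|t|}}\qquad\text{for all sufficiently negative }t .
\end{equation}
This completes the proof. \qed

\section{Proofs of Theorem \ref{thm2} and Theorem \ref{thm3}}

We first rewrite Theorem \ref{thm1} in terms of the arrival time. Let $U$ be a smooth solution of \eqref{AT} without critical points. Then $K_t=\{U\ge t\}$ is a smooth mean convex flow, and $DU=-\nu/H$. If $e_i$ are tangent to a level set, then
\begin{equation}\label{Hess}
D^2U(e_i,e_j)=-\frac{A_{ij}}H,\quad D^2U(e_i,\nu)=\frac{\nabla_iH}{H^2},\quad D^2U(\nu,\nu)=-\frac{\Delta H+|A|^2H}{H^3}.
\end{equation}
So Theorem \ref{thm1} bounds $|DU|$ by (i) and $|D^2U|$ by (iii). The normal derivative is $-H^{-1}\partial_t$. Hence, by the evolution equations, all higher derivatives of $U$ are controlled by $1/H$ and the tensors $\nabla^lA$. By (iii) they are bounded wherever $|DU|$ is also bounded away from zero.

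We use the definition of viscosity solution in \cite{ES}. Whenever a smooth function $\chi$ touches $u$ from above at a point, it is required that $\Delta\chi-D^2\chi(\omega,\omega)\ge-1$ there. The reverse inequality is required when $\chi$ touches $u$ from below. Here $\omega=D\chi/|D\chi|$ if $D\chi\ne0$. If $D\chi=0$, the inequality must hold for some $\omega$ with $|\omega|\le1$. This notion is stable under locally uniform convergence.

The next lemma is a local form of the elliptic regularization of \cite{ES}.

\begin{lemma}\label{lem4}
Let $u\in C(\overline B_R)$ be a viscosity solution of \eqref{AT} in $B_R\subset\R^N$. Then the function $(x,z)\mapsto u(x)$ is a uniform limit, on the ball of radius $R$ in $\R^{N+1}$, of smooth solutions of \eqref{AT} without critical points.
\end{lemma}

{\bf Proof of Lemma \ref{lem4}.} We first recall why two solutions $u,v\in C(\overline B_R)$ satisfy
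\begin{equation}\label{comp}
\max_{\overline B_R}(u-v)=\max_{\partial B_R}(u-v).
\end{equation}
If \eqref{comp} fails, then for some $\lambda\in(0,1)$ and all large $i$ the function $\lambda u(x)-v(y)-i|x-y|^4$ attains its maximum at interior points $x,y$. If $x=y$, then $v$ is touched from below by a function with zero Hessian, which is impossible. If $x\ne y$, the theorem on sums \cite[Theorem 3.2]{CIL} gives a unit vector $\omega$ and matrices $X\le Y$ such that
\[
-\lambda\le\tr X-X(\omega,\omega)\le\tr Y-Y(\omega,\omega)\le-1 .
\]
This is again impossible, so \eqref{comp} holds.

For $g\in C^\infty(\overline B_R)$ and $\epsilon>0$, consider the problem
\begin{equation}\label{reg}
\Delta u_\epsilon-\frac{D^2u_\epsilon(Du_\epsilon,Du_\epsilon)}{\epsilon^2+|Du_\epsilon|^2}=-1\ \text{ in }B_R,\qquad u_\epsilon=g\ \text{ on }\partial B_R .
\end{equation}
The coefficient matrix has eigenvalues in $(0,1]$ and trace at least $N-1\ge1$. So $g\pm L(R^2-|x|^2)$ are upper and lower barriers, for a large constant $L$ independent of $\epsilon$. They bound $u_\epsilon$ and its gradient on the boundary. The maximum principle for the differentiated equation then bounds $Du_\epsilon$ in $B_R$, independently of $\epsilon$. The same bounds hold if $-1$ and $g$ are multiplied by a factor in $[0,1]$. Hence \eqref{reg} has a smooth solution by \cite[Theorem 13.8]{GT}.

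Along a sequence $\epsilon\to0$, the functions $u_\epsilon$ converge uniformly to a viscosity solution of \eqref{AT} with boundary values $g$. By \eqref{comp}, this solution differs from $u$ by at most $\max_{\partial B_R}|u-g|$, which can be made arbitrarily small. Finally, $U(x,z)=u_\epsilon(x)+\epsilon z$ solves \eqref{AT} in $N+1$ variables and has no critical points. \qed

\medskip
{\bf Proof of Theorem \ref{thm2}.} Let $U_i$ be the solutions given by Lemma \ref{lem4}. For large $i$ their oscillation is less than $(m+1)R^2$. We apply Theorem \ref{thm1}, with $n=N$, to the flows $\{U_i\ge t\}$, starting at a time just below $\inf U_i$. By \eqref{Hess} we obtain the bounds \eqref{C11} for $U_i$, and hence for $u$. It follows that $U_i\to u$ in $C^1$ on the ball of radius $R/2$. Near a point where $Du\ne0$, all derivatives of $U_i$ are uniformly bounded, so $u$ is smooth there.

Now suppose that $u(0)=0$ and $Du(0)=0$. For the moment we regard $u$ as a function on $\R^{N+1}$ which is independent of the last variable. Let $\Phi(x,t)$ be the backward heat kernel of Lemma \ref{lem2}, centered at $(0,0)$. The local form of Huisken's monotonicity formula \cite[Proposition 4.17]{E} and Lemma \ref{lem1} give $\rho>0$ and $C_0<\infty$, independent of $i$, such that
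\[
\int_{-\rho^2}^0\int_{\{U_i=t\}\cap B_\rho}\Big(H-\frac{\langle x,\nu\rangle}{2|t|}\Big)^2\Phi\,d\mu\,dt\le C_0 .
\]
By the co-area formula, the left side is the integral over $B_\rho\cap\{U_i>-\rho^2\}$ of $J[U_i]$, where
\[
J[U]=\Big(1-\frac{\langle x,DU\rangle}{2U}\Big)^2\,\frac{\Phi(x,U)}{|DU|}\in[0,\infty]\quad\text{on }\{U<0\},
\]
and $J[U]=0$ on $\{U\ge0\}$. This expression is lower semicontinuous in $(U,DU)$. By Fatou's lemma, $J[u]$ is integrable near the origin.

The functions $u_r(x)=r^{-2}u(rx)$ have uniformly bounded second derivatives and vanish to first order at $0$. So for any sequence $r_i\to0$, a subsequence of $u_{r_i}$ converges in $C^1_{\rm loc}$ to an entire viscosity solution $v$ with $v(0)=0$. For every $L>0$, scaling gives
\[
\int_{B_L}J[u_r]=\int_{B_{Lr}}J[u]\longrightarrow0\qquad(r\to0).
\]
By Fatou's lemma again, $J[v]=0$ almost everywhere. Hence
\begin{equation}\label{homog}
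\langle x,Dv\rangle=2v\qquad\text{on }\{v<0\}.
\end{equation}

We now drop the extra variable. A viscosity solution of \eqref{AT} has no local minimum, so $\{v<0\}$ is not empty. By \eqref{homog}, this set is a cone on which $v$ is homogeneous of degree two and $Dv\ne0$. By the first part of the proof, $v$ is smooth there. Thus $\{v=-1\}$ is a smooth properly embedded hypersurface of $\R^N$ with
\[
H=\frac1{|Dv|}=\frac12\langle x,\nu\rangle>0 .
\]
In other words it is a mean convex self-shrinker. Proper self-shrinkers have polynomial volume growth \cite{CZ}. By Huisken \cite{H2} and Colding--Minicozzi \cite{CM1}, a connected complete embedded self-shrinker with polynomial volume growth and $H>0$ is a round sphere or cylinder. So a component of $\{v=-1\}$ has the form $\{|Px|^2=2j\}$, with $j$ and $P$ as in the statement. By homogeneity $v=-|Px|^2/(2j)$ where $Px\ne0$, and by continuity this holds everywhere.

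It remains to estimate the dimension of the critical set $\mathcal C$. Fix a small $\epsilon>0$. The critical set of each limit $v$ is a subspace of dimension at most $N-2$, and the convergence is in $C^1_{\rm loc}$. So for each $x\in\mathcal C$ there is $r_x>0$ such that, for $r<r_x$, the set $\mathcal C\cap B_r(x)$ lies within distance $\epsilon r$ of an $(N-2)$-plane. Let $\mathcal C_l$ be the set of $x\in\mathcal C$ with $r_x>1/l$. For $x\in\mathcal C_l$ and $r<1/l$, we can cover $\mathcal C_l\cap B_r(x)$ by $C\epsilon^{2-N}$ balls of radius $4\epsilon r$ with centers in $\mathcal C_l$. Iterating this covering gives
\[
\dim\mathcal C_l\le\frac{\log(C\epsilon^{2-N})}{\log(1/(4\epsilon))}.
\]
Since $\mathcal C=\bigcup_l\mathcal C_l$, the same bound holds for $\mathcal C$. Letting $\epsilon\to0$, we get $\dim\mathcal C\le N-2$. \qed

\medskip
{\bf Proof of Theorem \ref{thm3}.} If $f$ solves \eqref{trans}, then $U(x,z)=z-f(x)$ is a smooth solution of \eqref{AT} without critical points. The corresponding flow is $K_t=\{z\ge f(x)+t\}$.

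We first prove \eqref{transest}. We may assume that $f(0)=0$. On the ball of radius $R\ge1$ in $\R^{n+1}$ we have
\[
U>-R-mR^2\ge-(m+1)R^2 .
\]
So Theorem \ref{thm1} applies in this ball on the time interval $[-(m+1)R^2,0]$. Together with \eqref{Hess}, it gives \eqref{transest}.

Now let $f$ be entire. Clearly (b) implies (c). If (c) holds, there are $m>0$ and $R_i\to\infty$ such that $f\le mR_i^2$ on $B_{R_i}$. As above, $K_{t_i}$ contains the ball of radius $R_i$ for $t_i=-(m+1)R_i^2$. By Corollary \ref{cor2} the flow is convex, which is (a).

The implication from (a) to (b) is due to Wang \cite{Wa}, and it can also be seen as follows. A convex ancient flow which sweeps out $\R^{n+1}$ is noncollapsed by \cite[Theorem 1.2]{BLL}. So \eqref{size} holds. Restricting it to $z=0$, we find that $f\le|t|$ on $B_{\sqrt{|t|}}$ for all large $|t|$, which is (b). \qed

\begin{thebibliography}{99}

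\bibitem{An} B. Andrews, {\it Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem{BL} R. H. Bamler and Y. Lai, {\it Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, {\it Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969), 255--267.

\bibitem{BLL} T. Bourni, M. Langford and S. Lynch, {\it Collapsing and noncollapsing in convex ancient mean curvature flow}, J. Reine Angew. Math. 801 (2023), 273--305.

\bibitem{Br} S. Brendle, {\it A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015), 217--237.

\bibitem{BN} S. Brendle and K. Naff, {\it A local noncollapsing estimate for mean curvature flow}, arXiv:2103.15641.

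\bibitem{Ch} L. Cheng, {\it Local convexity and planarity estimates for mean curvature flow}, arXiv:2610.21903.

\bibitem{CZ} X. Cheng and D. Zhou, {\it Volume estimate about shrinkers}, Proc. Amer. Math. Soc. 141 (2013), 687--696.

\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, {\it Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012), 755--833.

\bibitem{CM2} T. H. Colding and W. P. Minicozzi II, {\it Differentiability of the arrival time}, Comm. Pure Appl. Math. 69 (2016), 2349--2363.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DDW} J. D\'avila, M. del Pino and J. Wei, {\it A Bernstein problem for translating solutions to the mean curvature flow}, arXiv:2609.04675.

\bibitem{E} K. Ecker, {\it Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

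\bibitem{ES} L. C. Evans and J. Spruck, {\it Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991), 635--681.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GJJ} C. Gui, H. Jian and H. Ju, {\it Properties of translating solutions to mean curvature flow}, Discrete Contin. Dyn. Syst. 28 (2010), 441--453.

\bibitem{HK} R. Haslhofer and B. Kleiner, {\it Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.

\bibitem{HIMW} D. Hoffman, T. Ilmanen, F. Mart\'{\i}n and B. White, {\it Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations 58 (2019), Paper No. 117.

\bibitem{H1} G. Huisken, {\it Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem{H2} G. Huisken, {\it Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

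\bibitem{HS} G. Huisken and C. Sinestrari, {\it Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999), 45--70.

\bibitem{Il} T. Ilmanen, {\it Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. 41 (1992), 671--705.

\bibitem{La} M. Langford, {\it Local convexity estimates for mean curvature flow}, arXiv:2103.16728.

\bibitem{LNZ} T.-K. Lee, K. Naff and J. Zhu, {\it Planarity and convexity for pinched ancient solutions of mean curvature flow}, arXiv:2504.17922.

\bibitem{SW} W. Sheng and X.-J. Wang, {\it Singularity profile in the mean curvature flow}, Methods Appl. Anal. 16 (2009), 139--155.

\bibitem{SX} J. Spruck and L. Xiao, {\it Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature}, Amer. J. Math. 142 (2020), 993--1015.

\bibitem{TZ} D. Tasayco and D. Zhou, {\it Uniqueness of grim hyperplanes for mean curvature flows}, Arch. Math. 109 (2017), 191--200.

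\bibitem{Wa} X.-J. Wang, {\it Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011), 1185--1239.

\bibitem{W1} B. White, {\it The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\bibitem{W2} B. White, {\it The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.

\bibitem{W3} B. White, {\it Subsequent singularities in mean-convex mean curvature flow}, Calc. Var. Partial Differential Equations 54 (2015), 1457--1468.

\end{thebibliography}

\end{document}
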